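# An effective transverse knot invariant from Khovanov–Rozansky homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** A braid presentation of a knot determines a map from its reduced $\mathfrak{sl}(N+1)$ homology to its reduced $\mathfrak{sl}(N)$ homology. We prove that this map is a transverse invariant. For every $N\ge 3$ it is effective: there are two transverse knots with the same knot type and self-linking number such that the map vanishes for exactly one of them. We also prove that Wu's transverse homologies $\mathcal H_N$ are determined by the classical invariants.

## 1. Introduction

Transverse links in the standard contact $S^3$ are closed braids modulo braid relations, conjugation and positive stabilization [OS, Wr]. Their classical invariants are the smooth link type and the self-linking number $sl$, which is the writhe minus the number of strands. An invariant is *effective* if it distinguishes two transverse knots with the same classical invariants.

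Effective invariants are known from knot Floer homology [NOT] and knot contact homology [Ng]. Khovanov-type theories have supplied many transverse invariants:

- Plamenevskaya's class $\psi$ [Pl] and Wu's $\mathfrak{sl}(N)$ versions of it [W1];
- the refinements and analogues of $\psi$ in [LNS, Co, Mo];
- Wu's homologies $\mathcal H_N$, defined from the potential $ax^{N+1}$ [W2, W3].

To my knowledge, none of these has been shown to be effective. The strongest earlier results are negative. For example, Lipshitz, Ng and Sarkar [LNS] proved that $\psi$ and its filtered refinement are unchanged by negative flypes.

We show that Khovanov–Rozansky homology does contain an effective invariant. Write $\overline H_N$ for reduced $\mathfrak{sl}(N)$ homology over $\mathbb Q$ [KR].

**Theorem A.** For every transverse knot $T$ and every $N\ge1$ there is a homogeneous map
$$\Phi_N(T)\colon \overline H_{N+1}(T)\longrightarrow \overline H_N(T)$$
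with the following properties.

1. Its isomorphism class, and in particular its rank, is a transverse invariant.
2. It vanishes if $T$ is a negative stabilization.
3. For every $N\ge3$, infinitely many knot types contain transverse knots $T,T'$ with $sl(T)=sl(T')$, $\Phi_N(T)\neq0$ and $\Phi_N(T')=0$.

The knots in (3) are given by braid words in §4. The self-linking number of $T$ is at least $2(N-2)$ below the maximum for its knot type, yet $\Phi_N$ shows that $T$ does not destabilize.

We also answer both questions posed in [W2] (Questions 1.3 and 1.9).

**Theorem B.** For every $N\geq 1$, the graded $\mathbb Q[a]$-module $\mathcal H_N$ of a transverse link is determined by the smooth link type and $sl$. Hence so is its decategorification $\mathcal P_N$.

Since $\overline H_1=\mathbb Q$, the map $\Phi_1$ is a functional on $\overline H_2$. Under duality it is the reduced Plamenevskaya class. **We do not decide whether $\Phi_1$ or $\Phi_2$ is effective.**

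The proof of Theorem A(3) has three steps. Highly twisted bands reduce the problem from knots to links (§4). A high power of the full twist reduces it to a knotted web, whose homology we compute (§§5–6). Nonvanishing then follows because a linear form symmetric in $X_1,\dots,X_{N-1}$ cannot divide $\prod_{i<N}(X_i-t)$.

## 2. Background

We use the equivariant foam construction of $\mathfrak{sl}(M)$ homology [RW, ETW]. A closed web $\Gamma$ has a graded state space $\mathcal F_M(\Gamma)$, and a knotted web has a complex $C_M$. These are defined over the symmetric polynomials in $X_1,\dots,X_M$, and we extend scalars to all polynomials.

Edges labelled $1$ are called *thin*. A dot $x$ on a thin edge has $q$-degree $2$ and satisfies $u(x)=0$, where
$$u(x)=u_M(x)=\prod_{i=1}^M(x-X_i).$$
The state space is free over $\mathbb Q[X][x]/(u(x))$. We write $u[x,y]=(u(x)-u(y))/(x-y)$. The reduced homology $\overline H_M$ of a knot is the homology of $C_M/(X_1,\dots,X_M,x)$, up to a $q$-shift.

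Braid words are read upward. A crossing of a thin strand with a $k$-labelled strand has complex
$$[\Theta\to\Lambda]\ \text{ if positive},\qquad [\Lambda\to\Theta]\ \text{ if negative}.$$
Here $\Theta$ is the merge–split web through the label $k+1$, and $\Lambda$ is the ladder with one rung, labelled $k-1$. The term $\Theta$ has (homological, $q$) shift $(-k,k)$ in the first complex and $(k,-k)$ in the second. For $k=1$, $\Lambda$ is the oriented resolution $\mathbb 1$, and the maps are the unzip and the zip. Both composites $\Lambda\to\Theta\to\Lambda$ and $\Theta\to\Lambda\to\Theta$ equal $\pm(x-x')$, where $x,x'$ are the dots on the two thin legs.

We use the following standard facts; see [ETW], [HRW] and [Wa, §§2–3].

**(F1)** $C_M$ is invariant, by local homotopy equivalences, under Reidemeister II and III moves and under sliding a vertex past a crossing. Up to shifts, it is invariant under Reidemeister I moves and under untwisting the two prongs of a merge or split. Only the Reidemeister I shift depends on $M$. A thin curl causes no homological shift, and a positive thin curl contributes $q^{1-M}$. For moves in which all edges point upward, the equivalences come from singular Soergel bimodules and do not depend on $M$.

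**(F2)** In the same sense, the positive full twist on labels $(1,k)$ is equivalent to a shift of $[\Theta\xrightarrow{x-x'}\Theta\xrightarrow{\text{unzip}}\mathbb 1]$.

**(F3)** Take an edge of $\Gamma$ with label $k$ and alphabet $y_1,\dots,y_k$. Put $\mathcal F=\mathcal F_M(\Gamma)$ and $\Pi=\prod_i(x-y_i)$.

- Adding a thin circle gives $\mathcal F[x]/(u)$.
- Zipping this circle to the edge gives $\mathcal F[x]/(u/\Pi)$. The zip is the projection, and the unzip is multiplication by $\pm\Pi$.
- Inserting a $(1,k-1)$ digon in the edge gives $\mathcal F[x]/(\Pi)$.

By (F2) and (F3), adding a positive thin meridian around that edge gives, up to shift, the complex
$$\mathcal F[x]/(u/\Pi)\xrightarrow{\,0\,}\mathcal F[x]/(u/\Pi)\xrightarrow{\,\Pi\,}\mathcal F[x]/(u).\tag{1}$$
Its first term is a direct summand. Its remaining homology is $\mathcal F[x]/(\Pi)$, two degrees higher.

## 3. The invariant

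Fix $N$. Put $t=X_{N+1}$ and $\mathbf k=\mathbb Q[X_1,\dots,X_N,t]$. We regard both $\mathcal F_N$ and $\mathcal F_{N+1}$ as defined over $\mathbf k$.

A web in the annulus is *annular* if all its edges run counterclockwise. A foam is annular if its generic horizontal slices are. Let $O^n$ denote $n$ concentric thin circles. Gorsky and Wedrich [GW, Theorem 1.2], building on [QR], proved that every annular web is, via annular foams, a direct summand of a sum of shifted copies of some $O^n$.

**Lemma 3.1.** There is a unique family of $\mathbf k$-linear maps $\Phi\colon\mathcal F_{N+1}(\Gamma)\to\mathcal F_N(\Gamma)$, for annular $\Gamma$, that commutes with annular foams and on $O^n$ is the quotient map
$$\mathbf k[x_1,\dots,x_n]/(u_{N+1}(x_j))_j\longrightarrow\mathbf k[x_1,\dots,x_n]/(u_N(x_j))_j.$$
These maps are homogeneous and surjective, and they are compatible with adding an outer thin circle.

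*Proof.* By the theorem just quoted, it suffices to show that the quotient map commutes with every annular foam $G\colon O^n\to O^n$.

Close $G$ with cups decorated by a polynomial $f$ and caps decorated by a polynomial $f'$. Write $\langle f',G,f\rangle_M$ for the evaluation. The Robert–Wagner formula [RW] expresses it as a signed sum, over colorings, of the decorations divided by $\prod_{i<j}(X_i-X_j)^{\chi(F_{ij})/2}$. Here $F_{ij}$ is the symmetric difference of the monochrome surfaces $F_i$ and $F_j$.

Since $G$ is annular, each $F_i$ is a union of spheres, one for each cap colored $i$. Decorate the caps additionally by $\prod_j(x_j-t)$. This kills every coloring that uses the color $N+1$. In any other coloring $F_{i,N+1}=F_i$, so the new decoration exactly cancels the denominators involving $t$. The sign of such a coloring is the same for $N$ and $N+1$. Therefore
$$\Big\langle f'\prod_j(x_j-t),\,G,\,f\Big\rangle_{N+1}=\langle f',G,f\rangle_N.$$
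Apply this identity to $G$ and to the identity foam. It shows that $\Phi(Gf)$ and $G\Phi(f)$ pair equally with every $f'$. The pairing is nondegenerate, so they are equal. ∎

Thus every closed braid, and more generally every annular knotted web, has a chain map $\Phi\colon C_{N+1}\to C_N$. For a knot, we define $\Phi_N$ to be the induced map on reduced homology.

A *mark* on a thin edge makes $C_M$ a complex of modules over $\mathbf k[x]/(u_M)$. The next lemma follows the basepoint arguments of [HN, LS].

**Lemma 3.2.** Moving a mark through a crossing does not change $C_M$ in the derived category of modules over the algebra of all the marks. For annular diagrams, this is compatible with $\Phi$.

*Proof.* Let $x,x'$ be the two positions. Let $\xi$ be the foam that reverses the differential at the crossing, with its sign chosen so that $[d,\xi]=x-x'$. Then $\xi^2=0$. Also $u[x,x']\xi=0$, because every coloring of $\xi$ gives $x$ and $x'$ different colors.

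Put $U=\mathbf k[x,x']/(u(x),u(x'))$. Then $C_M$ is a module over the dg algebra
$$\mathcal D_M=U\oplus\big(U/(u[x,x'])\big)\xi,\qquad d\xi=x-x'.$$
The annihilator of $x-x'$ in $U$ is generated by $u[x,x']$. So $\mathcal D_M\to\mathbf k[x]/(u)$ is a quasi-isomorphism, and the two positions of the mark give two sections of it. Both module structures are therefore quasi-isomorphic to $C_M\otimes^L_{\mathcal D_M}\mathbf k[x]/(u)$. The other marks commute with $\mathcal D_M$, and $\Phi$ is linear over the quotient map $\mathcal D_{N+1}\to\mathcal D_N$. ∎

For a closed braid with one mark on each component, put
$$P=\mathbf k[\text{marks}],\qquad A=P/(u_N(x): x\text{ a mark}).$$
Both rings act on $\mathbb Q$ by sending all variables to zero. The map $\Phi$ induces
$$\widehat\Phi\colon H(C_{N+1}\otimes^L_P\mathbb Q)\longrightarrow H(C_N\otimes^L_A\mathbb Q).$$
For a knot, $\widehat\Phi$ factors through $\Phi_N$. So $\widehat\Phi\ne0$ implies $\Phi_N\neq0$.

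**Proposition 3.3.** Up to isomorphisms preserving the homological grading, $\widehat\Phi$ and $\Phi_N$ are transverse invariants. Negative stabilization at a point with dot $x$ replaces $\Phi$ by $(x-t)\Phi$.

*Proof.* By Lemma 3.2 we may keep the marks away from each move. The equivalences for braid relations are annular foams, so they commute with $\Phi$. Cyclic permutation does not change the closed diagram.

By (F3), the complex of a positive stabilization is
$$C[y]/(u[x,y])\xrightarrow{\ \pm(x-y)\ }C[y]/(u(y)).$$
Setting $y=x$ on the second term gives a quasi-isomorphism to $C$ that commutes with $\Phi$.

The complex of a negative stabilization is the projection $C[y]/(u(y))\to C[y]/(u[x,y])$. It receives the quasi-isomorphism $\iota(v)=u[x,y]\,v$ from $C$. Since
$$u_{N+1}[x,y]=(x-t)\,u_N[x,y]+u_N(y),$$
we get $\Phi\iota=\iota\,(x-t)\Phi$. ∎

The same proof applies to annular knotted webs. Since $x=t=0$ in the reduced complex, Theorem A(1) and A(2) follow.

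## 4. The examples

Let $Y$ be a tangle with two inputs at the bottom and two outputs at the top. Let $Y^{\mathrm{tw}}$ be obtained by giving its two right legs a full twist with two positive crossings. These legs are oppositely directed. Write $\operatorname{tr}$ for closing the third strand of a three-strand tangle on the right, and place $Y$ on the first two strands.

**Lemma 4.1.** The tangles $\operatorname{tr}(\sigma_2^2\,Y\,\sigma_2^{-1})$ and $\operatorname{tr}(\sigma_2^{-1}\,Y\,\sigma_2^{2})$ are isotopic to $Y^{\mathrm{tw}}$ by isotopies fixing $Y$. As framed tangles, the first has an extra negative curl on the outgoing right leg, and the second has one on the incoming right leg.

*Proof.* In the first tangle, the outgoing leg forms a negative curl whose loop is clasped by the incoming leg. Turn the loop over. This removes the self-crossing and converts the clasp into the stated twist. In terms of rational tangles, it is the identity $1/(\frac12-1)=-2$. The second tangle is the first turned upside down. ∎

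### From links to knots

Fix a slot between positions $i$ and $i+1$ in a word for an $n$-strand braid $L$. Consider the following operation on the content $Y$ of the slot, which adds one strand:
$$Y\longmapsto c\,\sigma_{i+1}^{-1}\,Y\,\sigma_{i+1}^2\,c^{-1},\qquad c=\sigma_n\sigma_{n-1}\cdots\sigma_{i+2}.$$
Iterate it $m$ times. Let $L_m$ be the result with $Y=1$, and $L_m'$ the result with $Y=\sigma_i$.

For $Y=1$, the inserted word $c\sigma_{i+1}c^{-1}$ is a conjugate of $\sigma_n$ by an $n$-strand braid. So $L_m$ is transversely isotopic to $L$, and $sl(L_m')=sl(L)+1$. By Lemma 4.1, Reidemeister moves away from the slot turn both diagrams into the original one with $m$ full twists on the right legs of the slot. Thus $L'_m$ is $L$ with a twisted band attached.

The next lemma uses the idea, familiar from [Kr, Ro], that a long antiparallel twist approximates a free resolution.

**Lemma 4.2.** Suppose the two strands at the slot lie on different components of $L$. If $\widehat\Phi(L)\ne0$, then $\widehat\Phi(L'_m)\neq0$ for all large $m$.

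*Proof.* By Proposition 3.3, $\widehat\Phi(L_m)\neq0$ in some homological degree $j$ independent of $m$. Put the marks $x$ and $y$ of the two components on the left and right inputs of the slot. Let $P',A'$ be the rings obtained by omitting $y$; these are the rings for $L'_m$.

Write $\kappa C$ for the cone of $y-x$ on $C$. Then $\widehat\Phi(L_m)$ is the composite
$$H(\kappa C_{N+1}(L_m)\otimes^L_{P'}\mathbb Q)\xrightarrow{\Phi}H(\kappa C_N(L_m)\otimes^L_{A'}\mathbb Q)\xrightarrow{\nu}H(C_N(L_m)\otimes^L_A\mathbb Q),$$
where $\nu$ is induced by the ring map $A'[y]\to A$.

At the slot, the pair $(\pm\text{zip},\mathrm{id})$ defines a chain map $\eta\colon\kappa C(L_m)\to C(L'_m)$ that commutes with $\Phi$. It therefore suffices to show that $\nu$ factors through $\eta$ in degree $j$. This statement does not involve $\Phi$, so we may use the diagrams with $m$ full twists.

Let $S\subset C_N(L_m)$ and $S'\subset C_N(L'_m)$ be the subcomplexes in which at least one of the $2m$ twist crossings has its oriented resolution. The quotients lie in degrees at most $c_0-2m$, where $c_0$ is independent of $m$. Derived tensor products preserve this upper bound. So for large $m$ we may replace the two complexes by $S$ and $S'$.

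In every resolution occurring in $S$, the mark $y$ lies on a split component of the web that carries no other mark. By (F3), this component is a direct sum of shifted copies of a circle marked by $y$. This has two consequences.

- Each term of $S$ has the form $A\otimes_{A'}V$. Hence $S\otimes^L_AA'=S/(y-x)$, where $A\to A'$ sends $y$ to $x$.
- The unzip at the slot has image $(y-x)S$.

So the projection $\kappa S\to S/(y-x)$, which induces $\nu$, factors through $\eta\colon\kappa S\to S'$. ∎

### Two braids

From now through §6, let $N\ge3$ and $r=N-1$. In the following words each strand has a weight, and a strand of weight $r$ stands for $r$ parallel thin strands:
$$\gamma=\beta\cdot\sigma_1\sigma_2\cdot\sigma_3^2\,\underline{\sigma_2}\,\sigma_3^{-1}\cdot\sigma_1\cdot D,\qquad\text{with weights }(1,1,r,r),$$
$$\gamma'=\beta\cdot\sigma_1\sigma_2\cdot\sigma_3^{-1}\,\underline{\sigma_2}\,\sigma_3^{2}\cdot\sigma_1,\qquad\text{with weights }(1,1,r,1).$$

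Call the first three strands at the bottom $a,w,b$, and let $b_1,\dots,b_r$ be the thin strands of $b$. The braid $\beta=\Delta^{2k}$ consists of $k$ positive full twists on the $N$ thin strands $w,b_1,\dots,b_r$. The braid $D$ is one positive full twist inside the cable in the third position. The underline singles out a crossing for later use. The two braids differ by a weighted flype in the sense of Birman and Menasco [BM].

By Lemma 4.1, both closures are smoothly isotopic to the closure of
$$\beta\cdot\sigma_1\sigma_2\cdot\underline{\sigma_2}^{\,\mathrm{tw}}\cdot\sigma_1.\tag{2}$$
For $\gamma$, the twist $D$ cancels the negative curl of the cable. The components of this link are $a,w,b_1,\dots,b_r$. Counting crossings and strands gives
$$sl(\gamma')-sl(\gamma)=(3r-1-1)-\big(3r-r^2+r(r-1)-r\big)=2(N-2).$$

**Proposition 4.3.** For all large $k$, $\widehat\Phi(\gamma)\ne0$.

*Proof of Theorem A(3), given Proposition 4.3.* Apply Lemma 4.2 successively at the bottom of $\gamma$, between the thin positions $(1,2),(2,3),\dots,(N,N+1)$. This gives a transverse knot $T$ with $\widehat\Phi(T)\ne0$, and hence $\Phi_N(T)\neq0$.

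Attach the same twisted bands to $\gamma'$. The isotopies to (2) are supported away from the bands. So we obtain a knot of the same smooth type as $T$, with self-linking number $sl(T)+2(N-2)$. Stabilize it negatively $N-2\ge1$ times to get $T'$. Then $sl(T')=sl(T)$ and $\Phi_N(T')=0$.

As $k\to\infty$ we have $sl(T)\to\infty$. By Bennequin's inequality, infinitely many knot types occur. ∎

## 5. A web computation

For a thin crossing, the identity of $\Theta$ defines a crossing-change map $\sigma\to\sigma^{-1}$ of bidegree $(2,-2)$. Apply it to the $r$ thin crossings of $\underline{\sigma_2}$ in $\gamma$. After shifting the target, we obtain a map $\chi\colon C\to C^\circ$ of degree zero. Replacing $C$ by the mapping path complex of $\chi$, we have an exact sequence
$$0\to K\to C\xrightarrow{\chi}C^\circ\to0,\tag{3}$$
with connecting map $\delta$. This sequence commutes with $\Phi$. It is defined, naturally, when $\beta$ is replaced by any bounded complex of Soergel bimodules on $N$ strands.

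In this section we replace $\beta$ by the web $\Omega$ that merges the $N$ thin strands into one edge and splits them again. We place marks $a,w,b_1,\dots,b_r$ at the level just below $\Omega$. Put
$$Q=\prod_{i=1}^r(a-b_i).$$
Let $G_M$ be the state space of the closure of $\Omega$. It is the equivariant cohomology ring of the space of $N$ orthogonal lines in $\mathbb C^M$, and it is generated over $\mathbf k$ by $w,b_1,\dots,b_r$.

**Proposition 5.1.** After a homological shift independent of $M\in\{N,N+1\}$, the following hold.

**(a)** $H^0(C^\circ_M)=G_M[a]/\big((a-w)Q\big)$, with generator $g_M$. The only other homology is $H^{-2}(C^\circ_{N+1})\cong G_{N+1}$. The generators can be normalized so that
$$\Phi(g_{N+1})=\prod_{i=1}^r(b_i-t)\,g_N.$$

**(b)** The homology of $K_M$ lies in degrees $1$ and $2$. Moreover $H^1(K_M)=G_M[a]/(Q)$, with generator $z_M$.

**(c)** $H^0(C_N)\cong G_N[a]/(a-w)$ is a direct summand of $C_N$ in the derived category $D(A)$. The map $\chi$ is injective on it and sends a generator $e$ to $Qg_N$.

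**(d)** $\delta g_{N+1}=\ell\, z_{N+1}$, where $\ell$ is a $\mathbb Q$-linear combination of $a$, $w$, $b_1+\dots+b_r$ and $X_1+\dots+X_N+t$.

*Proof.* **Step 1: the complex $C^\circ$.** We have $\sigma_2\sigma_3^2\sigma_2^{-1}=\sigma_3^{-1}\sigma_2^2\sigma_3$. So the word with the changed crossing equals
$$\Omega\cdot\sigma_3^{-1}\cdot\sigma_1\sigma_2^2\sigma_1\cdot D.$$
The cabled crossing $\sigma_3^{-1}$ can be negatively destabilized $r$ times, once on each $b_i$, because at each stage the last generator occurs exactly once. This turns it into $D^{-1}$, which cancels $D$.

In the resulting diagram $\Omega\,\sigma_1\sigma_2^2\sigma_1$, slide $a$ onto the $N$-labelled edge. Formula (1), with $\Pi=(a-w)Q$, gives the homology stated in (a).

In this destabilized model, $\Phi$ is surjective on the last term of (1). So it sends a generator of $H^0$ to a generator. By Proposition 3.3, the $r$ negative stabilizations contribute the factor $\prod_i(b_i-t)$. This proves (a).

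**Step 2: a model for $K$.** Pass to the diagram (2). Write the upper half of $\Omega$ as a split into $w$ and an $r$-labelled edge, followed by a split $s$ of that edge into $b_1,\dots,b_r$. Slide $s$ along the cable until it lies just below the marks.

Now $b$ is an $r$-labelled edge, and the marks $b_i$ lie on a bubble. The bubble only extends scalars from $\mathbb Q[b_1,\dots,b_r]^{S_r}$ to $\mathbb Q[b_1,\dots,b_r]$.

When $s$ passes the underlined crossing, $\chi$ becomes a chain map
$$[\Theta s\to\Lambda s]\longrightarrow[\Lambda s\to\Theta s]$$
of bidegree $(2r,-2r)$. By the normalization in §2, such a map is a degree-zero endomorphism of the cyclic bimodule $\Theta s$, so it is a scalar.

This scalar is nonzero. Indeed, as complexes of bimodules, $\sigma$ and $\sigma^{-1}$ each have a single homology group, a standard bimodule. The thin crossing change induces multiplication by a root between these. The product of the $r$ crossing changes is therefore nonzero on bimodule homology.

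Gaussian elimination now identifies $K$ with the complex obtained by inserting $[\Lambda\xrightarrow{x-x'}\Lambda]$ at the underlined crossing. The two thin legs of $\Lambda$ are the two ends of the strand $a$, so $x-x'$ is null-homotopic. Thus the homology of $K$ consists of two copies, in consecutive degrees, of the homology of the closure of
$$\Omega\cdot\sigma_1\sigma_2\cdot\Lambda^{\mathrm{tw}}\cdot\sigma_1.$$

We simplify this diagram. The ladder $\Lambda$ splits $b$ into a thin edge $x$ and an $(r-1)$-labelled edge $y$, and merges $y$ with $a$.

- Each of the two crossings of the twist is between two legs of this merge. Remove it by sliding the vertex through it, deleting a positive thin curl, and untwisting the prongs.
- Slide the split of $\Lambda$ down through $\sigma_2$, and untwist the crossing of $a$ with $y$. What remains on the thin strands $(a,w,x)$ is $\sigma_1\sigma_2\sigma_1=\sigma_2\sigma_1\sigma_2$.
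- The first strand closes up, so this $\sigma_1$ is a third positive thin curl. The remaining $\sigma_2^2$ on $(w,x)$ is absorbed by the split of $\Omega$.

The result is the closure of $\Omega$ with an extra $(1,r-1)$ digon on $b$, whose thin edge is $a$. By (F3) its state space is $G_M[a]/(Q)$. So $H(K_M)$ is this module in two degrees $j,j+1$, with $j$ independent of $M$. Write $z_M$ for the generator in degree $j$.

**Step 3: the case $M=N$.** In (2), slide $\sigma_1\sigma_2$ down to a single crossing of $a$ with the $N$-labelled edge. The web $\Theta$ for this crossing contains the label $N+1$, so it vanishes. We may therefore change the sign of this crossing, at the cost of a shift.

Slide it back. The two crossings of $a$ with $w$ now cancel. What remains of $a$ and $b$ is a $(1,1)$-tangle on $b$. By Lemma 4.1, its closure is that of
$$\sigma_1^{-1}\sigma_2^2\sigma_1\sigma_2^{-1}=\sigma_2\sigma_1^2\sigma_2^{-2},$$
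which is the positive Hopf link. Hence $a$ is a positive meridian of $b$.

By Lemma 3.2, $C_N$ is isomorphic in $D(A)$ to a shift of (1) with $\Pi=Q$. Its homology consists of the summand $G_N[a]/(a-w)$ in some degree $d$, and of $G_N[a]/(Q)$ in degree $d+2$.

Now use the long exact sequence of (3), recalling that $H(C_N^\circ)$ lies in degree $0$.

- If $1\notin\{j,j+1\}$, then $H(C_N)$ is nonzero in two consecutive degrees.
- If $j=0$, then $H(C_N)$ is confined to degrees $0$ and $1$.

Both are impossible. So $j=1$, $d=0$ and $H^1(C_N)=0$. Consequently $\delta$ is onto, and $\delta g_N$ is a nonzero rational multiple of $z_N$. The kernel of $\delta$ is then generated by $Qg_N$. This proves (b) and (c).

**Step 4: the degree of $\ell$.** Write $\delta g_M=\ell_Mz_M$. We track how the $q$-degrees depend on $M$, starting from the diagram (2). The lowest generator of a circle labelled $n$ has degree $-n(M-n)$, and digons contribute shifts independent of $M$.

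For $C^\circ$, a Reidemeister II move gives the diagram of Step 1, whose total label is $N+1$. For $K$, we removed three positive thin curls and reached a web of total label $N$. Hence
$$\deg g_M=-(N+1)M+c_1,\qquad \deg z_M=-(N+3)M+c_2,$$
with $c_1,c_2$ independent of $M$. Since $\deg\ell_N=0$, we get $\deg\ell_{N+1}=2$. So $\ell=\ell_{N+1}$ is linear.

By Step 2, the sequence (3) is obtained by extension of scalars from polynomials symmetric in the $b_i$ and symmetric in $X_1,\dots,X_N,t$. This proves (d). ∎

## 6. Proof of Proposition 4.3

We now display $\beta$ or $\Omega$ in the notation. Put $R=\mathbb Q[w,b_1,\dots,b_r]$ and $\mathsf B=R\otimes_{R^{S_N}}R$. The ring $\mathsf B$ is the Soergel bimodule of $\Omega$. It acts on the complexes of §5 through the dots just below and just above $\Omega$.

The next lemma uses the idea, due to Abel and Hogancamp [AH], that high powers of the full twist resolve $R$ over $\mathsf B$.

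**Lemma 6.1.** For large $k$ there is a map $\pi$ from a shift of the Rouquier complex of $\beta$ to $\Omega$ such that:

1. $\pi\colon H^0(C^\circ_{N+1}(\beta))\to H^0(C^\circ_{N+1}(\Omega))$ is surjective;
2. $\pi\colon H^1(K_{N+1}(\beta))\to H^1(K_{N+1}(\Omega))$ is bijective.

*Proof.* Shift the minimal Rouquier complex of $\Delta$ so that it starts in degree $0$. Its first term is $\mathsf B$ [EW, Theorem 6.9]. Let $E$ be its $2k$-th tensor power, which represents $\beta$.

Each summand of $E^i$ with $i<2k$ has a tensor factor $\mathsf B$, so $E^i$ is a free $\mathsf B$-module. Since $\beta$ is a positive pure braid, the sequence $0\to R\to E^0\to E^1\to\cdots$ is exact. It splits over the left copy of $R$.

The algebra $\mathsf B$ is Frobenius over $R$. So the $\mathsf B$-duals of $E^0,\dots,E^{2k-1}$ begin a free resolution of $R$. Lift the augmentation $\mathsf B\to R$ to $(E^0)^\vee$ and dualize. This defines $\pi\colon E\to\mathsf B$.

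Let $Z$ be $C^\circ_{N+1}$ or $K_{N+1}$. The terms $E^{\ge2k}$ contribute to $Z(\beta)$ only in degrees at least $2k-c_0$, with $c_0$ independent of $k$. So for large $k$ and $i\le 1$,
$$H^i(Z(\beta))=\operatorname{Ext}^i_{\mathsf B}(R,Z(\Omega)),$$
and $\pi$ is the map induced by $\mathsf B\to R$.

Let $I=\ker(\mathsf B\to R)$. Dots slide through crossings, so $I$ annihilates $H(C(\Omega))$ and $H(C^\circ(\Omega))$.

*Proof of (2).* By the long exact sequence, $I^2$ annihilates $H^1(K(\Omega))$. This module is free of rank one over $G_{N+1}[a]/(Q)$. That ring is reduced: it is free over $\mathbf k$, and over the fraction field of $\mathbf k$ it is a product of fields. So $I$ itself acts by zero. Since $H^1$ is the lowest homology of $K(\Omega)$,
$$\operatorname{Ext}^1_{\mathsf B}(R,K(\Omega))=\operatorname{Hom}_{\mathsf B}(R,H^1(K(\Omega)))=H^1(K(\Omega)).$$

*Proof of (1).* By Proposition 5.1(a), the only obstruction to lifting a class in $H^0$ lies in $\operatorname{Ext}^3_{\mathsf B}(R,G_{N+1})$. The ring $G_{N+1}$ is free over $R$. So it suffices to show that $\operatorname{Ext}^*_{\mathsf B}(R,R)$ vanishes in odd degrees.

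Rename the variables of $R$ as $x_1,\dots,x_N$, and present $\mathsf B$ using power sums. Tate's resolution for complete intersections [Ta] computes this Ext as the Koszul homology of the elements
$$\sum_{j=1}^N j\,v_j\,x_i^{j-1}\in R[v_1,\dots,v_N],\qquad i=1,\dots,N,$$
where each $v_j$ has cohomological degree $2$.

Consider the stratum where the $x_i$ take exactly $m$ distinct values. It has dimension $m$, and over it these elements impose $m$ independent linear conditions on $v$. So their common zero set has dimension $N$, and they form a regular sequence. The Koszul homology is thus a quotient of $R[v]$, which lies in even degrees. ∎

*Proof of Proposition 4.3.* All elements below are chosen homogeneous. By Lemma 6.1, lift $g_{N+1}$ and $z_{N+1}$ to classes for $\beta$. By the injectivity in Lemma 6.1(2), the relation in Proposition 5.1(d) holds for the lifts. So there are a chain $g\in C^0_{N+1}(\beta)$ and a cycle $z\in K^1_{N+1}(\beta)$ with
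$$dg=\ell z,\qquad[\chi\pi g]=g_{N+1},\qquad[\pi z]=z_{N+1}.$$

Since $Qz_{N+1}=0$, there is $\varepsilon\in K^0_{N+1}(\Omega)$ with $d\varepsilon=Q\,\pi z$. Then
$$c=Q\,\pi g-\ell\,\varepsilon$$
is a cycle in $C_{N+1}(\Omega)$, and $[\chi c]=Qg_{N+1}$. By Proposition 5.1(a) and (c),
$$[\Phi c]=\prod_{i=1}^r(b_i-t)\,e.\tag{4}$$

Make $\mathbf k$ an $A$-module by $b_i\mapsto X_i$ and $a,w\mapsto X_N$. Denote this substitution by a bar. By Proposition 5.1(c), there is a homogeneous morphism $\rho\colon C_N(\Omega)\to\mathbf k$ in $D(A)$ with $\rho(e)=1$.

Let $F$ be the complex of free $P$-modules on symbols $g,\varepsilon,z$, with $dg=\ell z$ and $d\varepsilon=Qz$. Sending these symbols to $\pi g,\varepsilon,\pi z$ maps $F$ to $C_{N+1}(\Omega)$. Since $F$ is free, the composite with $\rho\Phi$ is represented by a homogeneous chain map $\varphi\colon F\to\mathbf k$. Equation (4) becomes
$$\overline Q\,\varphi(g)-\overline\ell\,\varphi(\varepsilon)=\prod_{i=1}^r(X_i-t).$$
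Both $\overline Q$ and the right side have polynomial degree $r$. So $\varphi(g)\in\mathbb Q$.

Suppose $\varphi(g)=0$. Then the linear form $\overline\ell$ divides the right side, so it is a nonzero multiple of one $X_i-t$. But by Proposition 5.1(d), $\overline\ell$ is symmetric in $X_1,\dots,X_r$, and $r\ge2$. This is a contradiction. Hence $\varphi(g)$ is a nonzero rational number.

Finally, let $F_0\subset F$ be the subcomplex spanned by $g$ and $z$. It maps to $C_{N+1}(\beta)$, the complex of $\gamma$. Because $\ell$ is linear, $g$ is a cycle in $F_0\otimes_P\mathbb Q$. It therefore defines a class $\widehat g\in H(C_{N+1}(\beta)\otimes^L_P\mathbb Q)$.

The map $\pi$ is given by annular foams, so it commutes with $\Phi$. Hence the functional
$$H(C_N(\beta)\otimes^L_A\mathbb Q)\xrightarrow{\ \rho\pi\ }H(\mathbf k\otimes^L_A\mathbb Q)\longrightarrow\mathbb Q$$
sends $\widehat\Phi(\widehat g)$ to $\varphi(g)\neq0$. ∎

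This completes the proof of Theorem A.

## 7. Wu's homologies are classical

In this section $a$ is Wu's variable, of degree $2$, and $\{j\}$ shifts the $a$-grading. We suppress the $x$-grading. All maps below shift it by fixed amounts, and all dimensions are counted in one $x$-degree at a time.

Let $L$ be a closed braid, $L_-$ a negative stabilization of it, and $s=sl(L)$. Write $\mathcal H_N=\mathcal H^+\oplus\mathcal H^-$ for the parts of $\mathbb Z_2$-degree $s$ and $s-1$. Let $H_N$ be unreduced $\mathfrak{sl}(N)$ homology, and put $h_i=\dim H^i_N$. Let $\mathscr H_N$ be the homology obtained by setting $a=0$ in Wu's complex $\mathcal C_N$. We use three results of Wu.

**(W1)** [W3, Theorem 1.4 and Remark 1.5]. The module $\mathcal H_N(L)$ lies in $a$-degrees at least $s$. The part $\mathcal H^-$ is killed by $a$, and
$$\mathcal H^{+,i}(L)\cong\mathbb Q[a]\{s\}^{l_i}\oplus\mathbb Q[a]\{s+2\}^{h_i-l_i}\oplus\mathcal T^i,\qquad a\mathcal T^i=0.$$

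**(W2)** [W3, Theorem 1.6]. There are exact sequences
$$0\to H^i_N[a]\{s\}\to\mathcal H^{+,i}(L_-)\to\mathcal H^{-,i-1}(L)\{-1\}\to0,$$
$$\cdots\to\mathcal H^{-,i+1}(L_-)\{1\}\to\mathcal H^{+,i}(L)\xrightarrow{f_i}H^i_N[a]\{s\}\to\mathcal H^{-,i+2}(L_-)\{1\}\to\cdots.$$

**(W3)** [W2, Theorems 1.2 and 1.5, Proposition 5.8]. The homotopy type of $\mathcal C_N$ is a transverse invariant, and
$$\mathcal C_N(L_-)\{2\}\simeq[\,\mathcal C_N(L)\hookrightarrow\mathcal C_N(L)\otimes(0,a)\,],$$
where $(0,a)$ is a Koszul factorization. This gives an exact triangle relating $\mathcal H_N(L_-)\{2\}$, $\mathcal H_N(L)$ and $\mathscr H_N(L)$.

*Proof of Theorem B.* Two transverse links with the same smooth type and the same $sl$ become transversely isotopic after equally many negative stabilizations on suitable components [FT]. So it suffices to show that $\mathcal H_N(L_-)$, $\mathscr H_N(L_-)$, $H_N$ and $s$ together determine $\mathcal H_N(L)$ and $\mathscr H_N(L)$.

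Modulo $a$, the inclusion in (W3) splits, and its cokernel is a fixed shift of $\mathcal C_N(L)/a$. So $\mathscr H_N(L)$ is a fixed shift of $\mathscr H_N(L_-)$.

The first sequence in (W2) determines the graded dimension of $\mathcal H^-(L)$. By (W1), this determines it as a module.

In the second sequence, $\mathcal H^-(L_-)$ is torsion and the target of $f_i$ is free. So $\ker f_i=\mathcal T^i$. By (W1), $\operatorname{coker}f_i$ is then concentrated in $a$-degree $s$ and has dimension $h_i-l_i$. Let $\tau_i$ be the dimension of $\mathcal T^i$ in $a$-degree $s$. The sequence thus determines $\mathcal T^i$ in all $a$-degrees greater than $s$, together with the numbers $\tau_i-l_{i-1}$.

By (W1) and (W2), $\mathcal H_N(L_-)$ vanishes in $a$-degree $s-2$. The triangle in (W3) therefore identifies $\mathcal H_N(L)$ with $\mathscr H_N(L)$ in $a$-degree $s$. This determines the numbers $\tau_i+l_i$.

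Hence we know every sum $l_i+l_{i-1}$. The homological grading is bounded, so we know every $l_i$ and then every $\tau_i$. By (W1), this determines $\mathcal H^+(L)$. ∎
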